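\documentclass[a4paper,12pt]{article}
\usepackage[margin=2cm]{geometry}
\usepackage{amsmath,amsthm,amssymb,cite}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{alg}[thm]{Algorithm}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\newcommand{\eps}{\varepsilon}
\newcommand{\ka}{\kappa}
\newcommand{\la}{\lambda}
\newcommand{\om}{\omega}
\newcommand{\p}{\partial}
\newcommand{\T}{\mathbb T^2}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\begin{document}

\begin{center}
{\large\bf Density of finite-gap potentials for the nonstationary Schr\"odinger
operator and the periodic KP-I equation}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

{\bf Abstract.} The operator $i\p_y+\p_x^2+u(x,y)$ with a real doubly periodic
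potential is considered. We prove that every smooth potential is a
$C^\infty$-limit of real finite-gap potentials with the same periods. No smallness
of the potential and no arithmetic condition on the periods are required.
Consequently, every smooth periodic solution of the KP-I equation is a limit of
finite-gap solutions on bounded time intervals. For KP-II, finite-gap
approximation is due to Krichever. For KP-I, the resonances are dense on the real
axis and cannot be examined separately. We remove all the high resonances together,
by integrating against a Cauchy-type kernel of a model problem, and iterate this
procedure.

\section{Introduction}

Consider the nonstationary Schr\"odinger equation
\begin{equation}\label{eq}
L\psi:=i\psi_y+\psi_{xx}+u(x,y)\psi=0,
\end{equation}
where the potential $u$ is a real function on the torus
$\T=(\mathbb R/2\pi\mathbb Z)\times(\mathbb R/2\pi\om^{-1}\mathbb Z)$, $\om>0$.
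Arbitrary periods in $x$ and $y$ reduce to these by scaling. The operator $L$ is
the Lax operator of the Kadomtsev--Petviashvili equation KP-I:
\begin{equation}\label{kp}
(u_t+6uu_x+u_{xxx})_x=3u_{yy}.
\end{equation}

A smooth potential is called \textit{finite-gap} if, for all sufficiently large
$j$, there are differential operators in $x$ of the form
$(-i\p_x)^j+\text{lower order terms}$, with coefficients in $C^\infty(\T)$, which
commute with $L$ and with each other. Such operators define an algebraic curve,
possibly singular, and $u$ is given by the algebro-geometric construction on this
curve (see \cite{BC23,Kr77,SW85}, and \cite{DN89} for reality conditions).

A basic question of the periodic theory is whether finite-gap potentials are dense.
For the Hill operator, the positive answer is due to Marchenko and Ostrovskii
\cite{MO87}. For Zakharov--Shabat systems, see \cite{Tk00,GK03,DM10,KK20}. In two
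dimensions, the closest result is Krichever's \cite{Kr89}. He constructed the
Riemann surface of Bloch solutions for the heat operator and proved the
approximation theorem for the associated equation KP-II (see also \cite{FKT03}).

In all these problems, the resonances of the free operator form a discrete set, and
each high resonance produces its own small gap or handle. For \eqref{eq}, the
harmonic $e^{i(mx+n\om y)}$, $m\ne0$, couples the free waves $e^{i(kx-k^2y)}$ with
the wave numbers
\begin{equation}\label{reson}
k_{mn}=-\frac{m^2+n\om}{2m},\qquad l_{mn}=k_{mn}+m.
\end{equation}
These points are dense in $\mathbb R$, so the construction of \cite{Kr89} does not
apply. As far as we know, the density question for \eqref{eq} has remained open,
even for small potentials. Here we answer it for all real potentials.

Our starting point is the work of Bondarenko and Gaidel \cite{BG21} on quadratic
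pencils, which develops the method of spectral mappings. They approximate a
potential by replacing its high spectral data with those of a model problem. They
also treat an unstable cluster of eigenvalues as a whole: individual residues give
way to one contour integral against the Wronskian kernel of the model. We apply
this idea to the dense set \eqref{reson}. The role of their kernel is played by the
Cauchy--Baker--Akhiezer kernel of Grinevich and Orlov \cite{GO89}, which encodes a
point of the Sato--Segal--Wilson Grassmannian \cite{SW85}.

Since no contour avoids the resonances, we spread the contour over an annulus, with
a density that vanishes on the real axis, as in the Helffer--Sj\"ostrand formula
\cite{HS89}. A power bound for the resolvent is then sufficient. We derive it from
the reality of $u$ by a positivity argument in the spirit of Mourre \cite{Mo81}.
Each correction reduces the domain of analyticity, and this loss is compensated by
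Newton's iteration, as in \cite{Mos61}.

The results are arranged as follows.
\begin{itemize}
\item Section~\ref{sec:main} introduces the main equation and solves it in formal
series.
\item Section~\ref{sec:est} contains the resolvent estimate near the real axis
(Lemma~\ref{lem:res}).
\item Section~\ref{sec:sol} constructs exact solutions of the main equation near a
given potential (Algorithm~\ref{alg} and Theorem~\ref{thm:sol}).
\item Section~\ref{sec:fg} proves the density of finite-gap potentials
(Theorem~\ref{thm:dense}) and of finite-gap solutions of KP-I
(Corollary~\ref{cor:kp}).
\item Section~\ref{sec:ex} shows how the construction acts on a single harmonic.
\end{itemize}

\section{Main equation}\label{sec:main}

This section sets up an equation whose solutions give Bloch functions of \eqref{eq}
that are holomorphic in a full neighbourhood of $k=\infty$.

Write $\av f_x$ and $\av f$ for the mean values in $x$ and over $\T$, and
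$(\cdot,\cdot)$, $\|\cdot\|$ for the scalar product and norm of $L_2(\T)$. Fix an
integer $s\ge3$. The Banach spaces
$$
X_0=H^s(\T),\quad X_1=\{f\colon f,f_x\in X_0\},\quad
X_2=\{f\colon f,f_x,f_{xx},f_y\in X_0\}
$$
are algebras. The arguments $x,y$ are usually omitted. Put
$$
f^*(k)=\overline{f(\bar k)},\qquad B^\dagger(k,l)=-\overline{B(\bar l,\bar k)}.
$$

Let $E(k)=k^2+e(k)$, where $e$ is a scalar function. We deal with functions $f(k)$,
dual functions $g(l)$, and kernels $B(k,l)$. On kernels, define
$$
D_1=-i\p_x+k-l,\qquad D_2=i\p_y+E(k)-E(l).
$$
On functions, drop the terms with $l$. On dual functions, drop those with $k$. The
operators $D_1,D_2$ commute and obey the Leibniz rule for products such as
$f(k)g(l)$, $B(k,\ka)f(\ka)$ and $B(k,\ka)B'(\ka,l)$. Set
\begin{align*}
L_kf&=(D_2-D_1^2+u)f=(i\p_y+\p_x^2+2ik\p_x+u+e(k))f,\\
L_l^tg&=(-D_2-D_1^2+u)g=(-i\p_y+\p_x^2-2il\p_x+u+e(l))g.
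\end{align*}
Thus $L_kf=0$ means that $e^{i(kx-E(k)y)}f$ solves \eqref{eq}. For a kernel $B$ and
a pair of kernels $\alpha=(\alpha_1,\alpha_2)$, put
$$
dB=(D_1B,D_2B),\qquad d\alpha=D_2\alpha_1-D_1\alpha_2,\qquad
W(f,g)=\big(fg,\ (D_1f)g-fD_1g\big).
$$
Then $ddB=0$, and the Leibniz rule gives Green's formulas
\begin{equation}\label{green}
dW(f,g)=(L_kf)g-fL_l^tg,\qquad
\av{(L_kf)g}_x=i\p_y\av{fg}_x+\av{fL_k^tg}_x.
\end{equation}

For $r\ge1$, let $\mathcal A_r(X)$ consist of the $X$-valued kernels that are
holomorphic for $r<|k|,|l|\le\infty$ and vanish when $k=\infty$ or $l=\infty$.
A \textit{model of radius $r$} is a pair $(A,e)$, where
$A=A^\dagger\in\mathcal A_r(X_2)$, the function $e=e^*$ is holomorphic for
$r<|k|\le\infty$, and $e(\infty)=0$. Write $A=\sum_{i,j\ge1}A_{ij}k^{-i}l^{-j}$ and
define
\begin{equation}\label{defG}
G=\frac1{k-l}+A,\quad \chi(k)=-\lim_{l\to\infty}lG,\quad
u=2i\p_xA_{11},\quad F=L_k\chi.
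\end{equation}
By the symmetry, $u$ is real, $\chi^*(l)=\lim_{k\to\infty}kG$, and
$F^*=L^t_l\chi^*$. Since $\chi=1-A_{11}/k+\dots$, we have $F(\infty)=0$.
The \textit{main equation} is
\begin{equation}\label{main}
dG=W(\chi,\chi^*).
\end{equation}
The \textit{defect} of a model and its size are
$$
\beta=dG-W(\chi,\chi^*),\qquad
\eps=\sup_{|k|,|l|>r}\big(\|\beta_1\|_{X_1}+\|\beta_2\|_{X_0}\big).
$$

\begin{lem}\label{lem:def}
For every model, $\beta_1\in\mathcal A_r(X_1)$ and
$\gamma:=\beta_2-(k+l)\beta_1\in\mathcal A_r(X_0)$. Moreover,
\begin{equation}\label{defect}
d\beta=\chi F^*-F\chi^*,\qquad \|F(k)\|_{X_0}\le Cr^2\eps,\qquad
\av{\chi(k)\chi^*(k)}_x=1-\av{\beta_1(k,k)}_x.
\end{equation}
\end{lem}

\begin{proof}
By the definitions,
\begin{align}
\beta_1&=1+(k-l)A-iA_x-\chi\chi^*,\label{b1}\\
\gamma&=iA_y+i(k+l)A_x+(e(k)-e(l))G+i(\chi_x\chi^*-\chi\chi_x^*).\label{ga}
\end{align}
Both expressions are holomorphic for $r<|k|,|l|\le\infty$. They vanish at
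$l=\infty$ because $lA\to1-\chi$, and at $k=\infty$ because $kA\to\chi^*-1$. The
first relation in \eqref{defect} follows from \eqref{green}, and the third from
\eqref{b1}. Next,
$$
d\beta=\big(i\p_y+i(k+l)\p_x+e(k)-e(l)\big)\beta_1-D_1\gamma.
$$
Letting $l\to\infty$, we get $F=-\lim l(i\p_x\beta_1+\gamma)$. Schwarz's lemma,
applied twice, gives the bound for $F$.
\end{proof}

By a \textit{contour measure} we mean a complex measure $\nu$ on an annulus
$r_1\le|\ka|\le r_2$, where $r<r_1\le r_2$, such that
$\int h\,d\nu=\frac1{2\pi i}\oint_{|\ka|=r_1}h\,d\ka$ for all $h$ holomorphic near
this annulus. The symbol $\circ$ denotes integration of a product with respect to
$\nu$ in the common variable. For an integrable kernel $B$ and $|k|,|l|>r_2$, define
\begin{equation}\label{defP}
(\mathcal PB)(k,l)=-G\circ B\circ G
=-\iint G(k,\ka)B(\ka,\la)G(\la,l)\,d\nu(\ka)\,d\nu(\la).
\end{equation}
Clearly, $\mathcal PB\in\mathcal A_{r_2}$, whether $B$ is holomorphic or not.

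\begin{lem}\label{lem:P}
If $B\in\mathcal A_{r'}$ with $r'<r_1$, then $\mathcal PB=B$. Furthermore,
\begin{equation}\label{kill}
G\circ\chi=0,\quad \chi^*\circ G=0,\quad
G\circ D_1\chi=-\beta_1\circ\chi,\quad (D_1\chi^*)\circ G=-\chi^*\circ\beta_1.
\end{equation}
\end{lem}

\begin{proof}
Move the contour to infinity. For $B\in\mathcal A_{r'}$, only the pole of $G$
contributes, so $G\circ B=B$ and $B\circ G=-B$. In $G\circ\chi$ and $\chi^*\circ G$,
this pole and the point at infinity cancel by \eqref{defG}. Also
$\chi^*\circ\chi=A_{11}-A_{11}=0$. To obtain the last two identities, apply $D_1$ to
the first two and use $D_1G=\chi\chi^*+\beta_1$.
\end{proof}

The next lemma is the periodic form of Sato's formal construction. The symbol
$\res$ denotes the coefficient of $k^{-1}$.

\begin{lem}\label{lem:formal}
Let $u\in C^\infty(\T)$ be real, and let $\av u_x=0$.

(i) There are formal series $\chi=1+\sum_{j\ge1}\chi_jk^{-j}$,
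$\chi_j\in C^\infty(\T)$, and $e=e^*=\sum_{j\ge1}e_jk^{-j}$ such that $L_k\chi=0$
and $\av{\chi\chi^*}=1$. Every formal Laurent series in $k^{-1}$ with coefficients
in $C^\infty(\T)$ that is annihilated by $L_k$ is a scalar series times $\chi$.

(ii) For any such $\chi$ and $e$, there is a formal series $A=A^\dagger$ that
satisfies \eqref{defG} and \eqref{main}. Moreover, $\res((D_1^j\chi)\chi^*)=0$ for
all $j\ge0$.
\end{lem}

\begin{proof}
(i) The equation $L_k\chi=0$ reads
$$
2i\p_x\chi_{j+1}+(i\p_y+\p_x^2+u)\chi_j+\sum_{q=1}^je_q\chi_{j-q}=0,
\qquad j\ge0,\quad\chi_0=1.
$$
It determines $\chi_{j+1}-\av{\chi_{j+1}}_x$, provided that the remaining terms have
zero $x$-mean. For $j=0$, this holds by assumption. For $j\ge1$, the mean
$\av{u\chi_j}_x$ does not involve $\av{\chi_j}_x$, so the condition prescribes
$i\p_y\av{\chi_j}_x+e_j$. This determines $e_j$, and $\av{\chi_j}_x$ up to a
constant. Integration by parts gives $(e-e^*)\av{\chi\chi^*}=0$, so $e=e^*$. Now
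divide $\chi$ by $\av{\chi\chi^*}^{1/2}$. The same recursion shows that the leading
coefficient of any formal solution is constant. This implies the uniqueness.

(ii) Let $\mathcal M$ be the set of finite sums $\sum a_jD_1^j\chi$ with
$a_j\in C^\infty(\T)$. It is invariant under $D_1$ and, since $L_k\chi=0$, under
$D_2$. It contains exactly one element with any prescribed polynomial part in $k$.
Let $\chi^{(j)}\in\mathcal M$ have the polynomial part $k^j$, and put
$$
G=-\sum_{j\ge0}\chi^{(j)}(k)l^{-j-1}=\frac1{k-l}+A,\qquad
\chi^\sharp(l)=1+\sum_{j\ge1}A_{1j}l^{-j}.
$$
Form $\beta_1$ and $\gamma$ with $\chi^\sharp$ in place of $\chi^*$. Their
coefficients at the powers of $l$ lie in $\mathcal M$, and they are $O(k^{-1})$ by
\eqref{b1}--\eqref{ga}. Hence $\beta=0$.

Then \eqref{green} gives $L^t_l\chi^\sharp=0$, and \eqref{b1} gives
$\av{\chi\chi^\sharp}_x=1$. By (i), $\chi^\sharp=\chi^*$. Therefore, $A$ and
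$A^\dagger$ both satisfy $1+D_1A=\chi\chi^*$. The leading homogeneous part of their
difference is annihilated by multiplication by $k-l$, so $A=A^\dagger$. Finally,
$\res(\chi^{(j)}\chi^*)=A_{1,j+1}-A_{1,j+1}=0$, and the series $\chi^{(j)}$ span
$\mathcal M$ over $C^\infty(\T)$.
\end{proof}

\section{Estimates near the real axis}\label{sec:est}

Here we improve the approximate Bloch function $\chi(\ka)$ of a model, separately
for each non-real $\ka$. Fix $K>0$, and let $R\ge4$. The small number $\eta>0$,
which depends only on $s$ and $\om$, is chosen in Lemma~\ref{lem:res}.

\medskip
\textbf{Assumption} $(\mathcal S)$: the model has radius $r\in[R,2R)$, and, for
$|k|,|l|>r$,
$$
\|A\|_{X_2}\le1,\qquad \|\chi-1\|_{X_2}+|e|+|e'|\le\eta,\qquad
\|u\|_{X_0}\le K,\qquad \eps\le1.
$$

In Sections~\ref{sec:est} and~\ref{sec:sol}, the constants $C$ depend only on
$s,\om,K$. For $|\ka|>r$, put $\tau=\im\ka$. Let $\varsigma=1$ if $\re\ka\ge0$, and
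$\varsigma=-1$ otherwise. Define
$$
\Pi_0a=\chi(\ka)\av{a\chi^*(\ka)}_x,\qquad
\Lambda_\ka=L_\ka-2i\varsigma\tau\Pi_0.
$$
The operator $\Lambda_\ka$ is a bounded perturbation of the Fourier multiplier
$-n\om-m^2-2\ka m$. We consider it on the domain of this multiplier in $L_2(\T)$.
Trigonometric polynomials form a core, and the adjoint operator is
$\Lambda_{\bar\ka}$.

\begin{lem}\label{lem:res}
There are $\eta>0$ and $C_0$ with the following property. If Assumption
$(\mathcal S)$ holds, $r<|\ka|\le2R$, and $|\tau|>C_0R^2\eps$, then $\Lambda_\ka$ is
invertible, and
\begin{equation}\label{res}
\|\Lambda_\ka^{-1}f\|\le C|\tau|^{-1}\|f\|,\qquad
\|\Lambda_\ka^{-1}f\|_{X_1}\le(CR/|\tau|)^{s+2}\|f\|_{X_0}.
\end{equation}
\end{lem}

\begin{proof}
Let $\varsigma=1$. In the other case, replace $m\ge0$ by $m\le0$ below.

\textbf{Step 1.} We construct an operator that almost commutes with $L_\ka$ and
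almost separates the signs of the $x$-frequency. For $m\ge0$, we have $|\ka+m|>r$.
Put
$$
\chi_{[m]}=\chi(\ka+m)e^{imx},\qquad \chi^*_{[m]}=\chi^*(\ka+m)e^{-imx},\qquad
\Pi a=\sum_{m\ge0}\chi_{[m]}\av{a\chi_{[m]}^*}_x,
$$
and define $F_{[m]}$, $F_{[m]}^*$ in the same way. With $c_m=E(\ka)-E(\ka+m)$,
$$
L_\ka\chi_{[m]}=F_{[m]}+c_m\chi_{[m]},\qquad
L_\ka^t\chi_{[m]}^*=F_{[m]}^*+c_m\chi_{[m]}^*.
$$
Let $a$ be a trigonometric polynomial. Since $\chi$ is bounded in $X_2$, the series
for $\Pi a$ converges in $L_2$ together with its derivatives $\p_y$ and $\p_x^2$. By
\eqref{green}, the terms with $c_m$ cancel in the commutator:
$$
[L_\ka,\Pi]a=\sum_{m\ge0}\Big(F_{[m]}\av{a\chi_{[m]}^*}_x
-\chi_{[m]}\av{aF_{[m]}^*}_x\Big).
$$
Lemma~\ref{lem:schur} and \eqref{defect} give $\|[L_\ka,\Pi]a\|\le CR^2\eps\|a\|$.

Let $P_+$ and $P_0$ be the projections onto the $x$-frequencies $m\ge0$ and $m=0$.
Put $M=-i\p_x$ and $\|a\|_{1/2}^2=(|M|a,a)+\|P_0a\|^2$. By Lemma~\ref{lem:schur},
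the operators $\Pi-P_+$ and $\Pi_0-P_0$ are $O(\eta)$ in both norms $\|\cdot\|$ and
$\|\cdot\|_{1/2}$.

\textbf{Step 2.} Put $\Pi_+=\Pi$, $\Pi_-=I-\Pi$ and $a_\pm=\Pi_\pm a$. Since $u$ is
real,
$$
\im(L_\ka a_\pm,a_\pm)=-2\tau(Ma_\pm,a_\pm)+\im e(\ka)\|a_\pm\|^2.
$$
Integrating $e'$ along the circle $|k|=|\ka|$ from the nearest real point, we get
$|\im e(\ka)|\le2\eta|\tau|$. On the other hand,
$L_\ka a_\pm=\Pi_\pm(\Lambda_\ka a+2i\tau\Pi_0a)\pm[L_\ka,\Pi]a$. Consequently, the
numbers $Q_\pm=(Ma_\pm,a_\pm)+\re(\Pi_\pm\Pi_0a,a_\pm)$ satisfy
$$
|\tau Q_\pm|\le C\|\Lambda_\ka a\|\,\|a\|+C(\eta|\tau|+R^2\eps)\|a\|^2.
$$
By Step 1, $Q_+-Q_-=(1+O(\eta))\|a\|_{1/2}^2$, and $\|a\|_{1/2}\ge\|a\|$. None of
these constants depends on $K$. For small $\eta$ and large $C_0$, we obtain
$|\tau|\|a\|\le C\|\Lambda_\ka a\|$. This extends to the whole domain and also holds
for the adjoint operator. The invertibility and the first estimate follow.

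\textbf{Step 3.} Let $a=\Lambda_\ka^{-1}f$ and $V=u+e-2i\tau\Pi_0$. The commutators
of $V$ with $\p_x$ and $\p_y$ have norms at most $CR$ in $H^j$, $0\le j\le s-1$.
Applying the first estimate to difference quotients, we obtain successively
$$
\|a\|_{H^j}\le C|\tau|^{-1}\big(\|f\|_{H^j}+R\|a\|_{H^{j-1}}\big),\qquad
j=1,\dots,s.
$$
Finally, $|n\om+m^2+2\ka m|\ge2|\tau m|$ implies
$2|\tau|\|a_x\|_{X_0}\le\|f-Va\|_{X_0}$. This proves the second estimate.
\end{proof}

\begin{lem}\label{lem:phi}
Let Assumption $(\mathcal S)$ hold. Put $p=s+3$ and
$\hat e(k)=-\av{F(k)\chi^*(k)}$. Then $\hat e=\hat e^*$, $\hat e(\infty)=0$, and
$|\hat e|\le CR^2\eps$. For non-real $\ka$ with $r<|\ka|\le2R$, there is
$\varphi(\ka)\in X_1$, measurable in $\ka$, such that
\begin{equation}\label{phi}
\|\varphi\|_{X_1}\le CR^C\eps|\tau|^{-p},\qquad
\|L_\ka\varphi+F+\hat e\chi\|_{X_0}\le CR^C\eps^2|\tau|^{-p}.
\end{equation}
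\end{lem}

\begin{proof}
The properties of $\hat e$ follow from \eqref{green} and \eqref{defect}. If
$|\tau|\le C_0R^2\eps$, take $\varphi=0$. Then \eqref{phi} holds because
$\eps\le C_0R^2\eps^2/|\tau|$ and $|\tau|\le2R$.

Otherwise, put $q=\av{F\chi^*}_x$. Let $z(y)$ be the periodic solution of
$iz'=-q-\hat e$ with zero mean, and set
$$
a=\Lambda_\ka^{-1}(q\chi-F),\qquad \varphi=z\chi+a,\qquad w=\av{a\chi^*}_x.
$$
This function $\varphi$ is piecewise continuous in $\ka$ and satisfies the first
estimate by \eqref{res}. Furthermore,
\begin{equation}\label{rem}
L_\ka\varphi+F+\hat e\chi=zF+2i\varsigma\tau w\chi.
\end{equation}
Multiply the equation for $a$ by $\chi^*$ and average in $x$. With
$b=1-\av{\chi\chi^*}_x$, formula \eqref{green} gives
$$
iw'-2i\varsigma\tau w=-\av{aF^*}_x-qb-2i\varsigma\tau bw.
$$
By \eqref{defect}, $\|b\|_{X_0}\le\eps$. So the right-hand side is at most
$CR^C\eps^2|\tau|^{-s-2}$ in $X_0$. The symbol on the left has modulus at least
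$2|\tau|$. This bounds $w$, and \eqref{rem} yields the second estimate.
\end{proof}

\section{Solvability of the main equation}\label{sec:sol}

The function $\varphi$ is not holomorphic. We now convert it into a holomorphic
correction of the model and iterate.

Let $0<\delta\le1$ and $r+4\delta<2R$. The notation $a\lesssim b$ means
$a\le C(R/\delta)^Cb$. By Lemma~\ref{lem:mu}, there is a contour measure $\mu$ on
$r+\delta\le|\ka|\le r+2\delta$ whose density is $\lesssim|\im\ka|^p$. Let
$\mathcal P$ be the operator \eqref{defP} for $\mu$, and let $\mathcal P'$ be this
operator for the measure $d\ka/(2\pi i)$ on the circle $|\ka|=r+3\delta$.

\begin{alg}\label{alg}
Let a model $(A,e)$ satisfy Assumption $(\mathcal S)$.
\begin{enumerate}
\item Take $\hat e$ and $\varphi$ from Lemma~\ref{lem:phi}.
\item Form the pairs
$$
\tilde\beta(\ka,\la)=\beta+\big(0,(\hat e(\ka)-\hat e(\la))G\big),\qquad
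\alpha=\tilde\beta-W(\varphi,\chi^*)-W(\chi,\varphi^*).
$$
\item For $\ka-\la\notin\mathbb Z$, solve the linear equation $D_1Z=-\alpha_1$ by
Fourier series in $x$.
\item Put $\hat A=\mathcal PZ$, $A^+=A+\hat A$, $e^+=e+\hat e$.
\end{enumerate}
\end{alg}

\begin{lem}\label{lem:step}
The pair $(A^+,e^+)$ is a model of radius $r+4\delta$. Its defect has size
$\eps^+\lesssim\eps^2$. For $|k|,|l|>r+4\delta$,
\begin{equation}\label{incr}
\|\hat A\|_{X_2}+\|\chi^+-\chi\|_{X_2}+\|u^+-u\|_{X_0}+|\hat e|+|\hat e'|
\lesssim\eps.
\end{equation}
\end{lem}

\begin{proof}
Throughout the proof, $D_2$, $d$, $\mathcal P$ and $\mathcal P'$ refer to the old
model.

\textbf{Step 1.} Let us estimate $Z$ on the annulus. By \eqref{green} and
\eqref{defect},
$$
d\alpha=-h(\ka)\chi^*(\la)+\chi(\ka)h^*(\la)+\varphi F^*-F\varphi^*
-(\hat e(\ka)-\hat e(\la))\beta_1,
$$
where $h=L_\ka\varphi+F+\hat e\chi$. Put
$$
\Delta=\min\{1,\operatorname{dist}(\ka-\la,\mathbb Z)\},\qquad
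\varpi=|\im\ka|^{-p}|\im\la|^{-p}.
$$
Then \eqref{phi} implies
$$
\|\alpha_1\|_{X_1}+\|\alpha_2\|_{X_0}\lesssim\eps\varpi,\qquad
\|d\alpha\|_{X_0}\lesssim\eps^2\varpi.
$$
The operator $D_1^{-1}$ has the symbol $(m+\ka-\la)^{-1}$, so it gains one
$x$-derivative with norm at most $CR/\Delta$. Since $D_1(D_2Z+\alpha_2)=-d\alpha$,
we obtain
\begin{equation}\label{estZ}
D_1Z+\alpha_1=0,\qquad \|D_2Z+\alpha_2\|_{X_0}\lesssim\eps^2\varpi/\Delta,\qquad
\|Z\|_{X_2}\lesssim\eps\varpi/\Delta.
\end{equation}
Here the bound for $Z_y$ follows from the middle relation. The function $1/\Delta$
is locally integrable with respect to area, so
\begin{equation}\label{int}
\iint\varpi\Delta^{-1}\,|d\mu(\ka)|\,|d\mu(\la)|\lesssim1.
\end{equation}
Hence $\hat A\in\mathcal A_{r+2\delta}(X_2)$, and $\|\hat A\|_{X_2}\lesssim\eps$ for
$|k|,|l|\ge r+3\delta$. Cauchy's estimates give \eqref{incr}.

We have $\overline{\alpha_1(\bar\la,\bar\ka)}=\alpha_1(\ka,\la)$, which implies
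$Z^\dagger=Z$. The symmetries of $G$ and $\mu$ give $\hat A^\dagger=\hat A$. Thus
$(A^+,e^+)$ is a model.

\textbf{Step 2.} Call a pair of kernels \textit{negligible} if its norm in
$X_1\times X_0$ is $\lesssim\eps^2$. Write $\approx$ for equality up to a pair that
is negligible for $|k|,|l|>r+4\delta$. By \eqref{kill}, the operators $\mathcal P$
and $\mathcal P'$ annihilate every product $f(k)g(l)$ with $f=\chi$ or $g=\chi^*$.
If $f=D_1\chi$ or $g=D_1\chi^*$, they produce an additional factor $\eps$. In
particular, $\mathcal PW(\varphi,\chi^*)\approx0$ and
$\mathcal PW(\chi,\varphi^*)\approx0$. Together with \eqref{estZ}--\eqref{int}, this
gives
\begin{equation}\label{c1}
\mathcal P\,dZ\approx-\mathcal P\alpha\approx-\mathcal P\tilde\beta
=-\mathcal P'\tilde\beta.
\end{equation}
The last equality holds because $\tilde\beta$ is holomorphic for $|k|,|l|>r$.

By the Leibniz rule,
$$
d\hat A=\mathcal P\,dZ-dG\circ Z\circ G-G\circ Z\circ dG.
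$$
Substitute $dG=W(\chi,\chi^*)+\beta$, and let $|k|=|l|=r+3\delta$. The terms with
$\beta$ are negligible. The terms with $W$ are products in which one factor is
$\chi(k)$, $D_1\chi(k)$, $\chi^*(l)$ or $D_1\chi^*(l)$, and the other is
$\lesssim\eps$. Since $\mathcal P'\mathcal P=\mathcal P$ by Lemma~\ref{lem:P}, it
follows that
\begin{equation}\label{c2}
\mathcal P'd\hat A\approx\mathcal P\,dZ.
\end{equation}

With $\hat\chi=\chi^+-\chi$, the new defect equals
$$
\beta^+=\tilde\beta+d\hat A-W(\hat\chi,\chi^*)-W(\chi,\hat\chi^*)
-W(\hat\chi,\hat\chi^*)+\big(0,(\hat e(k)-\hat e(l))\hat A\big).
$$
The operator $\mathcal P'$ maps each of the last four terms to a negligible pair.
Therefore, \eqref{c1} and \eqref{c2} yield $\mathcal P'\beta^+\approx0$.

\textbf{Step 3.} It remains to remove $\mathcal P'$. By Lemmas~\ref{lem:def}
and~\ref{lem:P}, $\beta_1^+=\mathcal P'\beta_1^+$, so
$\|\beta_1^+\|_{X_1}\lesssim\eps^2$. By Lemma~\ref{lem:def},
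$$
\beta_2^+(\infty,l)=\lim_{k\to\infty}k\beta_1^+,\qquad
\beta_2^+(k,\infty)=\lim_{l\to\infty}l\beta_1^+.
$$
These functions vanish at infinity and are $\lesssim\eps^2$ outside the circle of
radius $r+4\delta$. The kernel
$\beta_2^+-\chi(k)\beta_2^+(\infty,l)-\beta_2^+(k,\infty)\chi^*(l)$ belongs to
$\mathcal A_{r+2\delta}$, so it equals $\mathcal P'\beta_2^+$ by Lemma~\ref{lem:P}.
Hence $\|\beta_2^+\|_{X_0}\lesssim\eps^2$.
\end{proof}

\begin{thm}\label{thm:sol}
Let $u_0\in C^\infty(\T)$ be real, $\av{u_0}_x=0$, and let $s\ge3$, $N\ge1$. For
every sufficiently large $R$, the main equation \eqref{main} is satisfied by a model
of radius $R+1$ that is smooth in $x,y$, fulfills Assumption $(\mathcal S)$ with
$K=\|u_0\|_{X_0}+1$, and has a potential $u$ with
$$
\|u-u_0\|_{H^s}\le R^{-N}.
$$
\end{thm}

\begin{proof}
\textbf{Step 1.} Take the formal solution for $u_0$ from Lemma~\ref{lem:formal}, and
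keep the terms of total degree at most $N_1\ge2$ in $k^{-1},l^{-1}$. This gives a
model with the potential $u_0$. Its defect is a polynomial in $k^{-1},l^{-1}$
without terms of degree below $N_1-2$. Regarded as a model of radius $R$, it has
$\eps_0=O(R^{2-N_1})$, while $A$, $\chi-1$, $e$ and $e'$ are $O(R^{-1})$.

\textbf{Step 2.} Apply Algorithm~\ref{alg} repeatedly with $\delta_j=2^{-j-3}$,
$r_0=R$ and $r_{j+1}=r_j+4\delta_j$. Then $r_j\uparrow R+1$. As long as Assumption
$(\mathcal S)$ holds, Lemma~\ref{lem:step} gives $\eps_{j+1}\le K_j\eps_j^2$ and
bounds the increment \eqref{incr} by $K_j\eps_j$. Here
$K_j=C_1R^{C_1}2^{C_1j}$, and $C_1$ does not depend on $N_1$.

The numbers $t_j=2^{C_1}K_j\eps_j$ satisfy $t_{j+1}\le t_j^2$. Choose
$N_1>C_1+N+2$. For large $R$, we have $t_0\le R^{-N}/2$, so the sum of all the
increments is at most $R^{-N}$. By induction, Assumption $(\mathcal S)$ holds at
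every step. The models converge uniformly for $|k|,|l|>R+1$, and the limit has zero
defect.

\textbf{Step 3.} Suppose that the limit $A$ is holomorphic with values in $H^j$,
$j\ge s$. The equality $\beta_1=0$ and \eqref{b1} show the same for $A_x$. Then
$\gamma=0$ and \eqref{ga} show it for $A_y$. By induction, $A$ is smooth in $x,y$.
\end{proof}

\section{Finite-gap approximation}\label{sec:fg}

We now show that the potentials of Theorem~\ref{thm:sol} are finite-gap. The point
is that their higher KP symmetries span a finite-dimensional space. The passage from
this property to commuting operators is standard (cf.\ \cite{Mu84,Kr06}).

Let $u$ and $\chi$ be as in Lemma~\ref{lem:formal}. For a real polynomial $f$, there
is a unique operator $B_f=\sum b_j(x,y)(-i\p_x)^j$ such that
$$
\phi_f:=\sum b_jD_1^j\chi-f(k)\chi=O(k^{-1}).
$$
Its order and leading coefficient are those of $f$.

\begin{lem}\label{lem:sym}
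The commutator $[L,B_f]$ is the multiplication by the purely imaginary function
$v_f=-2i\p_x\res(f\chi\chi^*)$, and $L_k\phi_f=v_f\chi$. If $v_f=0$ for all $f$ in a
subspace of finite codimension, then $u$ is finite-gap.
\end{lem}

\begin{proof}
The commutator is a differential operator in $x$. With $-i\p_x$ replaced by $D_1$,
it maps $\chi$ to $L_k\phi_f=2i\p_x\res\phi_f+O(k^{-1})$. So it has order zero and
equals $2i\p_x\res\phi_f$. By Lemma~\ref{lem:formal}(ii),
$\res\phi_f=\res(\phi_f\chi^*)=-\res(f\chi\chi^*)$, which is real.

If $v_f=0$, then $\phi_f$ is a scalar series times $\chi$. Hence $e^{ikx}\chi$ is a
common formal eigenfunction of all such $B_f$. Their commutators annihilate it and
therefore vanish. Finally, a subspace of finite codimension contains monic
polynomials of all large degrees.
\end{proof}

\begin{thm}\label{thm:dense}
Let $\om>0$ be arbitrary, and let $u_0\in C^\infty(\T)$ be real. Then there are real
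finite-gap potentials $u_j$ on $\T$ such that $\av{u_j}_x=\av{u_0}_x$ and
$u_j\to u_0$ in $C^\infty(\T)$. In particular, real finite-gap potentials are dense
in $L_2(\T;\mathbb R)$ and in every $H^s(\T;\mathbb R)$.
\end{thm}

\begin{proof}
A function of $y$ commutes with differential operators in $x$, so we may assume that
$\av{u_0}_x=0$. Since $s$ in Theorem~\ref{thm:sol} is arbitrary, it suffices to
prove that the potential $u$ from that theorem is finite-gap. By \eqref{defect}, its
function $\chi$ satisfies $L_k\chi=0$ and $\av{\chi\chi^*}_x=1$. Thus
Lemma~\ref{lem:sym} applies to the expansion of $\chi$ at infinity, and every
$\phi_f$ is holomorphic for $|k|>R+1$. In this proof, the constants may depend on
the model, but not on $f$.

\textbf{Step 1.} Put $v=v_f$ and $\phi=\phi_f-\av{\phi_f\chi^*}\chi$. Then
$\phi=\phi_1k^{-1}+\phi_2k^{-2}+\dots$ and $L_k\phi=v\chi$. The function
$w=\av{\phi\chi^*}_x$ has zero mean, and $iw'=\av{v\chi\chi^*}_x$ by \eqref{green}.
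So $\|w\|\le C\|v\|$.

Let $|\ka|=\rho:=R+2$ and $\tau=\im\ka\ne0$. We have
$\Lambda_\ka\phi=(v-2i\varsigma\tau w)\chi$. Lemma~\ref{lem:res} with $\eps=0$ and
the inequality $2|\tau|\|\phi_x\|\le\|v\chi-(u+e)\phi\|$ give
$$
\|\phi(\ka)\|+\|\phi_x(\ka)\|\le C|\tau|^{-2}\|v\|.
$$
On this circle, $|1-\rho^2/\ka^2|=2|\tau|/\rho$. The function
$(1-\rho^2/k^2)^2\phi(k)$ has the same first two coefficients as $\phi$. Cauchy's
formula therefore yields
\begin{equation}\label{coef}
\|\phi_1\|+\|\p_x\phi_2\|\le C\|v\|.
\end{equation}

\textbf{Step 2.} The coefficients of $k^0$ and $k^{-1}$ in $L_k\phi=v\chi$ are
$$
2i\p_x\phi_1=v,\qquad (i\p_y+\p_x^2)\phi_1=v\chi_1-u\phi_1-2i\p_x\phi_2.
$$
Let $v_{mn}$ be the Fourier coefficients of $v$. Then $v_{0n}=0$, and \eqref{coef}
gives $\sum|k_{mn}v_{mn}|^2\le C\|v\|^2$. Since $v$ is purely imaginary,
$|v_{-m,-n}|=|v_{mn}|$. Also $k_{-m,-n}=l_{mn}$. Hence
$$
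\sum_{m\ne0,\ n}\Big(\frac{m^2+|n|\om}{|m|}\Big)^2|v_{mn}|^2\le C\|v\|^2.
$$
The weight tends to infinity as $|m|+|n|\to\infty$. So the unit ball of the real
linear space $\{v_f\}$ is precompact in $L_2$, and this space has finite dimension.
Lemma~\ref{lem:sym} completes the proof.
\end{proof}

For the next statement, we use the local well-posedness of \eqref{kp} given by the
energy method \cite{IN98}. Real data in $H^s(\T)$, $s\ge3$, with zero $x$-mean
generate a unique local solution, which depends continuously on the data. Smooth
data stay smooth on the interval of existence.

\begin{cor}\label{cor:kp}
Let $u$ be a real smooth solution of \eqref{kp} on $\T\times[0,T]$ with
$\av u_x=0$. Then there are real smooth solutions $u_j$ on $\T\times[0,T]$,
finite-gap for every $t$, that converge to $u$ in $C([0,T];H^s)$ for all $s$.
\end{cor}

\begin{proof}
Approximate $u|_{t=0}$ by the potentials constructed above. By the well-posedness,
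the corresponding solutions exist on $[0,T]$ for large $j$ and converge to $u$. In
view of Lemma~\ref{lem:sym}, it suffices to show that the equality $v_f=0$ is
preserved along any smooth solution.

Equation \eqref{kp} means that $L$ commutes with the skew-symmetric operator
$$
S=\p_t+4\p_x^3+6u\p_x+3u_x-3i\p_x^{-1}u_y.
$$
Choose the series of Lemma~\ref{lem:formal} smoothly in $t$, and put
$S_k=e^{-ikx}Se^{ikx}$. Then $L_kS_k\chi=-e_t\chi$. Pairing with $\chi^*$ gives
$e_t=0$, so $S_k\chi=c(k,t)\chi$. The normalization $\av{\chi\chi^*}=1$ gives
$c+c^*=0$. For $\varrho=\chi\chi^*$ and
$J=\chi_x\chi^*-\chi\chi^*_x+2ik\varrho$, these equations imply the classical
identities
$$
i\varrho_y=-J_x,\qquad \varrho_t+\varrho_{xxx}+6u\varrho_x=3iJ_y.
$$
Therefore, $v=v_f$ solves $v_t+v_{xxx}+6(uv)_x=3\p_x^{-1}v_{yy}$. It follows that
$\frac d{dt}\|v\|^2\le6\|u_x\|_\infty\|v\|^2$. So $v$ vanishes for all $t$ if it
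vanishes at $t=0$.
\end{proof}

\begin{remark}
We do not claim that the curves of the approximating potentials are nonsingular, or
that the convergence in Corollary~\ref{cor:kp} is uniform for all time. The reality
of $u$ is essential in Lemma~\ref{lem:res}, so complex potentials are not covered.
\end{remark}

\section{Example}\label{sec:ex}

Let us see in what sense $\mathcal P$ truncates spectral data. Take the model $A=0$,
$e=0$. By \eqref{b1}--\eqref{ga}, the linearized main equation has the solutions
$$
B_{mn}(k,l)=\frac{e^{i(mx+n\om y)}}{(k-k_{mn})(l-l_{mn})},\qquad m\ne0,
$$
with the potentials $-2me^{i(mx+n\om y)}$. Let $\theta$ be the cutoff function from
Lemma~\ref{lem:mu}. The Cauchy--Pompeiu formula gives
$$
\mathcal PB_{mn}=\theta(k_{mn})\theta(l_{mn})B_{mn}.
$$
A harmonic is kept if both its resonances lie in $|k|\le r+\delta$. It is deleted if
one of them lies in $|k|\ge r+2\delta$. Although the resonances are dense, only
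finitely many harmonics survive, because
$\max\{|k_{mn}|,|l_{mn}|\}=(m^2+|n|\om)/(2|m|)$. This is why the main equation is
written for a kernel with two spectral variables.

\section{Appendix}

Two elementary facts were used above.

\begin{lem}\label{lem:schur}
Let $\|f_m\|_{H^3}\le a$ and $\|g_m\|_{H^3}\le b$ for $m\in\mathbb Z$. Then the
operator $h\mapsto\sum_mf_me^{imx}\av{hg_me^{-imx}}_x$ has norm at most $Cab$ with
respect to both $\|\cdot\|$ and $\|\cdot\|_{1/2}$.
\end{lem}

\begin{proof}
By the Cauchy--Schwarz inequality, the $j$-th Fourier coefficient in $x$ of
$f\in H^3(\T)$ is at most $C(1+|j|)^{-5/2}\|f\|_{H^3}$, uniformly in $y$. For fixed
$y$, our operator is thus a product of two matrices with entries bounded by
$Ca(1+|j-m|)^{-5/2}$ and $Cb(1+|j-m|)^{-5/2}$. The weight of $\|\cdot\|_{1/2}$
changes the exponent to $-2$. Schur's test applies in both cases.
\end{proof}

\begin{lem}\label{lem:mu}
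In the notation of Section~\ref{sec:sol}, there is a smooth function $\theta$, equal
to $1$ for $|\ka|\le r+\delta$ and to $0$ for $|\ka|\ge r+2\delta$, such that
$|\bar\p\theta|\lesssim|\im\ka|^p$. The measure $\mu$ with the area density
$-\pi^{-1}\bar\p\theta$ is a contour measure, and
$\overline{\int h\,d\mu}=\int h^*d\mu$.
\end{lem}

\begin{proof}
Write $\ka=e^{a+ib}$. Choose a real smooth function $t(a)$, equal to $1$ for
$e^a\le r+\delta$ and to $0$ for $e^a\ge r+2\delta$, with
$|t^{(j)}|\le C(R/\delta)^j$ for $j\le p+1$. Choose a real, smooth, odd,
$\pi$-periodic function $\sigma$ with $\sigma(b)=b$ for $|b|\le\pi/4$. Put
$$
\theta=\sum_{j=0}^p\frac{t^{(j)}(a)(i\sigma(b))^j}{j!}.
$$
If $\operatorname{dist}(b,\pi\mathbb Z)\le\pi/4$, then
$(\p_a+i\p_b)\theta=t^{(p+1)}(a)(i\sigma(b))^p/p!$. On the rest of the annulus,
$|\im\ka|\ge1$. This gives the estimate. Stokes' formula shows that $\mu$ is a
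contour measure, and the symmetry follows from $\theta^*=\theta$.
\end{proof}

\end{document}
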